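\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{Hearing the twists of a hyperbolic 3-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\eps}{\varepsilon}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\newcommand{\done}{\hfill$\square$\medskip}
\begin{document}
\maketitle

\begin{abstract}
The Laplace spectrum of a closed hyperbolic 3-manifold gives a weighted
count of the geodesics of each length. This leaves room for
\emph{subtle twins}: isospectral manifolds whose geodesics cannot be matched
by length and twist. We show that the room is small.
An arithmetic manifold, congruence or not, has no subtle twin once the degree
of its invariant trace field exceeds an absolute constant.
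In every degree greater than two, any discrepancy is one-dimensional: the
spectra on forms and tensors differ by the spectra of finitely many circles.
One fixed finite list of Laplacians determines the lengths and twists of
all arithmetic manifolds.
We also treat non-arithmetic manifolds with integral traces and
generic trace field, where at most one explicit kind of geodesic can go
unmatched.
\end{abstract}

\subsection*{Introducing subtle twins}

The flat 3-manifolds Tetra and Didi of Doyle and Rossetti \cite{dr} are
isospectral although their geodesics do not correspond. In Selberg's formula,
two geodesics that twist by a quarter turn weigh as much as four that twist
by a half turn. Doyle and Rossetti asked for hyperbolic 3-manifolds that
behave this way, or for a reason why there are none. They stressed that the
trace formula alone supplies no such reason. Bartel and Page \cite{bp} have
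since found the behavior in some small arithmetic orbifolds.

Here we take up the other half of the problem. When does the spectrum
determine the twists after all? And if it doesn't, what can the failure look
like?

A \emph{manifold} will be a closed, connected, oriented hyperbolic 3-manifold
$M=\mathbf{H}^3/\Gamma$. An element $\gamma\ne1$ of $\Gamma$ gives a closed
geodesic with length $\ell$ and twist $\theta$. We record these in the
\emph{multiplier} $\Lambda$, or in the \emph{trace} $T$:
\[
\Lambda=e^{\ell+i\theta},\qquad T=\Lambda+\Lambda^{-1}=(\mathrm{tr}\,\gamma)^2-2 .
\]
The traces generate a non-real number field $k\subset\C$, the
\emph{invariant trace field}. We write $d$ for its degree and $\bar k$ for its
complex conjugate. The manifold is \emph{arithmetic} just if $k$ has exactly
one complex place, all traces are algebraic integers, and every real embedding
of $k$ sends all traces into $[-2,2]$ \cite[Chapters 3 and 8]{mr}.

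Let $n_M(\Lambda)$ count the unoriented closed geodesics with multiplier
$\Lambda$, where a geodesic that runs $p$ times around a primitive one counts
$1/p$. The geodesics of $M$ and $M'$ \emph{match at length $\ell$} if
\[
n_M(\Lambda)+n_M(\bar\Lambda)=n_{M'}(\Lambda)+n_{M'}(\bar\Lambda)
\qquad\mbox{whenever }|\Lambda|=e^\ell .
\]
If they match at all lengths, then by induction on length there is a bijection
of primitive geodesics preserving length and twist, apart from handedness.
If $M$ and $M'$ are isospectral on functions but their geodesics fail to
match, we call them \emph{subtle twins}.

Besides its spectrum on functions, $M$ has a \emph{spin $m$ spectrum} for
each $m\ge0$, defined in the next section. Spin $0$ is functions, spin $1$
is coclosed 1-forms, and higher spins belong to symmetric tensors.
Isospectral manifolds with matching geodesics agree in all spins. In
particular they have the same spectra on forms and the same Betti numbers.

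Our first result says that arithmetic subtle twins can differ only a little.

\head{Theorem 1.}
{\it Let $M$ be arithmetic with $d\ge3$, and let $M'$ be any manifold
isospectral to $M$ on functions. To each of the finitely many quadratic
extensions $K$ of $k$ generated by a root of unity there is attached a
length $\ell_K$, with these properties.
\begin{enumerate}
\item[(a)] The geodesics of $M$ and $M'$ match at every length that is not an
integer multiple of some $\ell_K$.
\item[(b)] For each $m$, the spin $m$ spectra of $M$ and $M'$ differ by a
finite integer combination of arithmetic progressions
$r_0+(2\pi/\ell_K)\Z$.
\end{enumerate}}

Such a progression is the spectrum of $i\,d/dx$ on a flat line bundle over a
circle of length $\ell_K$. So Theorem 1 is a hyperbolic counterpart of the
one-dimensional relation between Tetra and its covering torus noted in
\cite{dr}.

The second result says that usually they cannot differ at all.

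\head{Theorem 2.}
{\it (a) An arithmetic manifold with $d>1000$ has no subtle twin.

(b) There is an absolute constant $N$ such that, if $M$ is arithmetic and
$M'$ has the same spectra as $M$ in spins $0,1,\ldots,N$, then their
geodesics match.}

\medskip
The third result does not need arithmeticity. Call $k$ \emph{generic} if it has
no subfields but $\Q$ and $k$, and $k\bar k$ contains no quadratic extension of
$k$. For $d\ge7$ this holds whenever the Galois group of the normal closure is
$S_d$ or $A_d$.

\head{Theorem 3.}
{\it Suppose that the traces of $M$ are algebraic integers, and that $k$ is
generic with $d\ge7$. Let $M'$ be isospectral to $M$ on functions.
Then, for a suitable orientation of $M'$, we have
$n_M(\Lambda)=n_{M'}(\Lambda)$ whenever $\Lambda+\Lambda^{-1}\notin\Z$.
The exception is unnecessary if $M$ has no geodesic with $T\in\Z$, or if $M$
and $M'$ are also isospectral on 1-forms.}

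\medskip
Traces are automatically integral when $M$ is not Haken \cite{bass}.
There is no geodesic with $T\in\Z$ if some real embedding sends all traces
into $[-2,2]$.

If $M$ is arithmetic and $k\cap\R=\Q$, then $k$ has no proper subfields except
$\Q$, and complex conjugation acts as a transposition. The Galois group is
then $S_d$, by Jordan's theorem, so for these fields Theorem 3 lowers the
bound in Theorem 2(a) from $1000$ to $6$. For instance, an arithmetic manifold
whose trace field has prime degree at least $7$ has no subtle twin.

\head{Note.} We never assume that $M'$ is arithmetic or commensurable with
$M$, or that either group is a congruence group.

\subsection*{Selberg}

For $m\in\Z$, let $S_m(M)$ be the multiset of numbers $r$ such that the
representation of $\mathrm{PSL}_2(\C)$ induced from the character
$\Lambda\mapsto e^{ir\ell+im\theta}$ occurs in
$L^2(\Gamma\backslash\mathrm{PSL}_2(\C))$. We have $S_{-m}=-S_m$.
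For $m=0$ the numbers $1+r^2$ are the nonzero eigenvalues of the Laplacian,
each listed once with $r$ and once with $-r$. For $m\ne0$ the set $S_m$ is
real, locally finite, and of polynomial growth. The \emph{spin $m$ spectrum}
is $S_m\cup S_{-m}$.

Put
\[
D(\Lambda)=|T-2|=2\cosh\ell-2\cos\theta .
\]
The trace formula (see \cite{sw}, \cite[Appendix B]{ll}, \cite{dm}) says that
for $\phi\in C_c^\infty(\R)$, with the appropriate sign convention for
the Fourier transform,
\[
\frac12\sum_{r\in S_m}\hat\phi(r)
=\Vol(M)I_m(\phi)+J_m(\phi)
+\sum_\Lambda\frac{\ell\,n_M(\Lambda)}{D(\Lambda)}
\bigl(e^{im\theta}\phi(\ell)+e^{-im\theta}\phi(-\ell)\bigr).
\]
Here $I_m$ and $J_m$ are distributions that do not depend on $M$.

Suppose from now on that $M$ and $M'$ are isospectral on functions. They have
the same volume, by Weyl's law. They have the same set of lengths, because
for $m=0$ the coefficients of the last sum are positive. They agree in spin $m$
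just if, for every $\ell$,
\begin{equation}\label{spin}
\sum_{|\Lambda|=e^\ell}
\frac{n_M(\Lambda)-n_{M'}(\Lambda)}{D(\Lambda)}\cos m\theta=0 .
\end{equation}

We are given (\ref{spin}) only for $m=0$, which is one equation for each
length. But the unknowns are rational and the coefficients are algebraic, so
every Galois conjugate of the equation holds as well.

\head{Note.} A single length can certainly balance. If $2\cosh\ell$ is an
integer $T$, then $T-2$ untwisted geodesics weigh the same as $T+2$ geodesics
with twist $\pi$. This is the source of the exception in Theorem 3.

\subsection*{Fields}

We first put $M'$ on the same footing as $M$. Throughout,
$G=\Gal(\bar\Q/\Q)$, $c\in G$ is complex conjugation,
$H=\Gal(\bar\Q/k)$, and $\bar H=cHc$.

\head{Lemma 1.}
{\it For a suitable orientation, $M'$ has invariant trace field $k$.
If the traces of $M$ are integral, so are those of $M'$.
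If $M$ is arithmetic, so is $M'$.}

\head{Proof.}
Let $k'$ be the field of $M'$. Take a large prime $p$ that splits completely
in the normal closure $L$ of $kk'$. The subgroup of $\Gamma'$ generated by
squares is Zariski dense in the restriction of scalars from $k'$ to $\Q$ of a
form of $\mathrm{PSL}_2$. By strong approximation \cite{weis}, it maps onto
the product of the groups $\mathrm{PSL}_2(\mathbf{F}_p)$ over the primes of
$k'$ above $p$.

Fix a prime $\mathfrak P$ of $\bar\Q$ above $p$, with Frobenius element $g$.
Then $g$ fixes $L$. Choose a coset $C$ of the kernel of reduction, so that the
traces $T'$ of its elements satisfy three conditions:
\begin{itemize}
\item $T'$ has different residues at the different primes of $k'$ above $p$;
\item $T'^2-4$ is a non-square modulo $\mathfrak P$;
\item $\bar T'^2-4$ is a nonzero square modulo $\mathfrak P$.
\end{itemize}
The last two conditions concern different primes of $k'$, since $k'$ is not
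real. On $C$, the trace $T'$ generates $k'$, and $g$ inverts $\Lambda'$ while
fixing $\bar\Lambda'$.

Take a multiplier $\Lambda$ of $M$ with $|\Lambda|=|\Lambda'|$. Since $g$ either
fixes or inverts each of $\Lambda$ and $\bar\Lambda$,
\[
\Lambda'^2=\frac{\Lambda'\bar\Lambda'}{g(\Lambda'\bar\Lambda')}
=\frac{\Lambda\bar\Lambda}{g(\Lambda\bar\Lambda)}
\in\{1,\ \Lambda^2,\ \bar\Lambda^2,\ \Lambda^2\bar\Lambda^2\}.
\]
Comparing absolute values, $T'=\pm T$ or $T'=\pm\bar T$. So $k'$ lies in $k$ or
in $\bar k$, and by symmetry it equals one of them. Orient $M'$ so that $k'=k$.
Now $T'=\pm\bar T$ is possible only when $k=\bar k$, in which case conjugation
permutes the real embeddings of $k$. Thus the traces on $C$ inherit
integrality, and in the arithmetic case they are bounded at the real places.

Finally, suppose the traces on $C$ are bounded at a place of $k$. The trace in
the adjoint representation is $T'+1$, and every finite-index subgroup of
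$\Gamma'$ spans the full algebra of $3\times3$ matrices there. Pairing with a
basis of such matrices shows that the coset $C$ is bounded at this place.
Hence $\Gamma'$ is bounded there, and its multipliers have absolute value $1$.
This gives the last two statements. \done

Define the \emph{discrepancy} $\delta$ by
\[
\delta(\Lambda)=\begin{cases}
n_M(\Lambda)-n_{M'}(\Lambda),& k\ne\bar k,\\
n_M(\Lambda)+n_M(\bar\Lambda)-n_{M'}(\Lambda)-n_{M'}(\bar\Lambda),& k=\bar k.
\end{cases}
\]
It is rational, and it vanishes unless $T\in k$. The geodesics match at any
length where $\delta$ vanishes.

Write $[x]$ for a unit mass at $x$, and put
\[
W_m=\sum_\Lambda\frac{\ell\,\delta(\Lambda)}{D(\Lambda)}
\bigl(e^{im\theta}[\ell]+e^{-im\theta}[-\ell]\bigr).
\]
Subtract the trace formulas for $M$ and $M'$, adding in those of their mirror
images if $k=\bar k$. We get the only two facts about spectra that we need.

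\head{Balance.} $W_0=0$. That is, $\sum_{|\Lambda|=e^\ell}\delta(\Lambda)/D(\Lambda)=0$
for every $\ell$.

\head{Discreteness.} Each $W_m$ is a tempered distribution, and its Fourier
transform is a locally finite combination of point masses on $\R$.

\subsection*{Coincidences}

In this section and the next two, $M$ is arithmetic. We need to know which
twists can occur together at one length.

Call $\Lambda$ \emph{admissible} if $|\Lambda|>1$, and $T=\Lambda+\Lambda^{-1}$
is an integer of $k$ that every real embedding sends into $[-2,2]$.
The discrepancy is supported on admissible numbers.

An admissible $\Lambda$ is a unit, and it does not lie in $k$: otherwise a real
embedding would send it to $\pm1$, or, for $d=2$, it would be a root of unity.
So $K=k(\Lambda)$ is a totally complex quadratic extension of $k$.
By Dirichlet's theorem, the units of $K$ of relative norm $1$ form a group
\[
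U\times\langle\eps\rangle,
\]
where $U$ is a group of roots of unity, of even order $w$. These units have
absolute value $1$ above the real places of $k$. By Kronecker's theorem we may
therefore take $|\eps|>1$. The admissible elements of $K$ are the $\xi\eps^j$
with $\xi\in U$ and $j\ge1$. We set $\ell_K=\log|\eps|$.

\head{Lemma 2.}
{\it Let $\Lambda$ and $\Lambda'$ be admissible, with $|\Lambda|=|\Lambda'|$.
Then $\Lambda'\in U\Lambda$, or else $k=\bar k$ and
$\bar\Lambda'\in U\Lambda$. If $k\ne\bar k$ then $\bar T\notin k$.}

\head{Proof.}
Let $\chi$ and $\bar\chi$ be the characters of $H$ and $\bar H$ given by
$g\Lambda=\Lambda^{\chi(g)}$ and $g\bar\Lambda=\bar\Lambda^{\bar\chi(g)}$.
If $g\in H\setminus\bar H$, then $gc$ restricts to a real embedding of $k$, so
$|g\bar\Lambda|=1$. This proves the last statement. It also shows that for
$g\in H$,
\[
\frac1\ell\log|g(\Lambda\bar\Lambda)|=
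\begin{cases}\chi(g)+\bar\chi(g),&g\in\bar H,\\ \chi(g),&g\notin\bar H.\end{cases}
\]
The left side is the same for $\Lambda'$ as for $\Lambda$.

If $k\ne\bar k$, then $\chi'=\chi$ on $H\setminus\bar H$. The complement of a
proper subgroup generates the group, so $\chi'=\chi$. If $k=\bar k$, then
$\chi+\bar\chi=\chi'+\bar\chi'$, so $\chi$ is $\chi'$ or $\bar\chi'$.
Hence $\Lambda'$, or in the second case perhaps $\bar\Lambda'$, lies in $K$.
Two admissible elements of $K$ with the same absolute value differ by an
element of $U$. \done

When $k=\bar k$ the discrepancy is invariant under conjugation. So in all
cases Balance becomes
\begin{equation}\label{bal}
\sum_{\xi\in U}\frac{\delta(\xi\Lambda)}{D(\xi\Lambda)}=0 .
\end{equation}

\head{Lemma 3.}
{\it If $d\ge3$ and $\delta(\Lambda)\ne0$, then $K=k(U)$.}

\head{Proof.}
Since $U$ has relative norm $1$, the alternative is $U=\{\pm1\}$. Put
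$b=(\Lambda+1)/(\Lambda-1)$, so that $b^2=(T+2)/(T-2)$.
Equation (\ref{bal}) has just two terms, and it says that $|b|^2$ is rational.
Therefore $\bar b\in K$ and $\bar b^2\in k$, which means that $\bar\Lambda\in K$
and $\bar T\in k$. By Lemma 2 we have $k=\bar k$, and so
$\bar\Lambda=\pm\Lambda$.

If $\bar\Lambda=\Lambda$, then $b^2=|b|^2$ is rational, and so is $T$.
But $|T|>2$, while $k$ has a real embedding sending $T$ into $[-2,2]$.
If $\bar\Lambda=-\Lambda$, then $\delta(-\Lambda)=\delta(\Lambda)$, and the
two terms of (\ref{bal}) have the same sign. Both cases are impossible. \done

Only finitely many roots of unity have degree at most $2d$, so only finitely
many fields $K$ are involved. This proves Theorem 1(a).

By Lemma 2, the lengths $\ell_K$ of these fields have pairwise irrational
ratios. (If $k=\bar k$, each of these fields is its own conjugate.)

\subsection*{One-dimensional}

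Assume $d\ge3$. We will now find the discrepancy explicitly, up to a periodic
factor.

A \emph{power sum} is a function $j\mapsto\sum p_i(j)\alpha_i^j$, with
polynomial coefficients $p_i$ and distinct nonzero \emph{bases} $\alpha_i$.
It is determined by its values at large integers. Call it
\emph{trigonometric} if its coefficients are constant and its bases have
absolute value $1$. We use two known theorems.
\begin{itemize}
\item The Hadamard quotient theorem of Pourchet and van der Poorten
\cite{vdp,rum}: if $A$ and $B$ are power sums, and for every $j\ge1$ we have
$B(j)\ne0$ and $A(j)/B(j)\in\Z$, then $A/B$ is a power sum.
\item Fatou's lemma: the bases of an integer-valued power sum are algebraic
integers.
\end{itemize}

Fix one of the fields $K$. For $\xi\in U$ and $j\ge1$, put
\[
a_\xi(j)=j\,\delta(\xi\eps^j),\qquad D_\xi(j)=D(\xi\eps^j),\qquad
u_\xi=a_\xi/D_\xi .
\]
Note that $D_\xi$ is a power sum. Also $a_\xi(j)$ is an integer. Indeed, a
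geodesic with multiplier $\xi\eps^j$ has a primitive ancestor whose multiplier
is an admissible element $\xi'\eps^{j'}$ of $K$, so it counts $j'/j$.

\head{Isolating one field.}
Let
\[
Q(x)=\prod_{K'\ne K}\bigl(1-e^{2\pi ix/\ell_{K'}}\bigr),
\]
the product being over the other fields. This vanishes at all multiples of the
$\ell_{K'}$, and at no nonzero multiple of $\ell_K$.

The distribution $QW_m$ is a sum of point masses on $\ell_K\Z$, so its Fourier
transform is periodic. The transform is also locally finite, being a finite
combination of translates of the transform of $W_m$. So it has finitely many
atoms per period. By Poisson summation, the mass of $QW_m$ at $j\ell_K$ is a
trigonometric power sum in $j\in\Z$. For $j\ge1$ this mass is
\[
\ell_K\,Q(j\ell_K)\,(\eps/|\eps|)^{jm}\sum_{\xi\in U}\xi^m u_\xi(j).
\]
Let $m$ run from $0$ to $w-1$ and invert the finite Fourier transform. We find
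that
\[
E_\xi(j)=Q(j\ell_K)\,u_\xi(j)
\]
is a trigonometric power sum for each $\xi$. The quotient
$a_\xi=E_\xi D_\xi/Q$ takes integer values, so it is a power sum, and its bases
are algebraic integers.

\head{Passing to a progression.}
Consider the group generated by the conjugates of the bases of the $a_\xi$,
and by the square roots of the conjugates of $\eps$. Consider also the larger
group obtained by adjoining the bases of the $E_\xi$ and of $Q(j\ell_K)$.
Choose an even $q$ that kills the torsion of both, and let
$\Omega_0\subset\Omega$ be their groups of $q$th powers. These are free
abelian groups, and $\Omega_0$ is stable under $G$.

Restrict $j$ to a progression $j=j_0+qt$. Our power sums, as functions of $t$,
now lie in the group ring $\C[t][\Omega]$. This is a Laurent polynomial ring,
and so has unique factorization. Two binomials $\kappa\alpha^t-1$ and
$\kappa'\alpha'^t-1$ are coprime in it when $\alpha$ and $\alpha'$ are
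multiplicatively independent.

Fix $\xi$ and drop it from the notation, writing $\Lambda=\xi\eps^j$. Up to a
unit, $D=(\Lambda-1)(\bar\Lambda-1)$. Since $|\eps|\ne1$, this is coprime to $Q$.
From $aQ=ED$ we conclude that $D$ divides $a$, so $u$ is a power sum.

Now grade the ring by degree in $t$ and by the absolute value of the base. In a
domain graded by an ordered group, factors of a nonzero homogeneous element are
homogeneous. So $uQ=E$ shows that $u$ is trigonometric. In particular $a=uD$
has constant coefficients, and we can work in $\C[\Omega_0]$.

\head{Conjugating.}
An automorphism of $\C$ acts on $\C[\Omega_0]$ through coefficients and bases,
which is the same as acting on values. It therefore fixes $a$.

For each embedding $\sigma$ of $k$, choose an extension to $K$ and put
\[
b_\sigma=\sigma(\Lambda)^{1/2}-\sigma(\Lambda)^{-1/2}\in\C[\Omega_0].
\]
Here $\sigma(\Lambda)^{1/2}$ is a constant times $(\sigma(\eps)^{q/2})^t$.
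Since $b_\sigma^2=\sigma(T)-2$, automorphisms permute the $b_\sigma$ up to
sign. We have $D=\pm b_{\mathrm{id}}b_c$, so $a$ is divisible by every
conjugate of $b_{\mathrm{id}}b_c$.

For $\sigma\ne\tau$, the elements $b_\sigma$ and $b_\tau$ are coprime unless
$\sigma(\eps)$ and $\tau(\eps)$ are multiplicatively dependent. Suppose they are
dependent, and choose $g\in G$ with $g\sigma=\mathrm{id}$ on $k$. Then
$|g\tau(\eps)|\ne1$, so $g\tau=c$ on $k$. Thus $\sigma$ has at most one such
partner $\tau$, and $b_\sigma b_\tau$ divides $a$. It follows that
\[
a=F\prod_\sigma b_\sigma,\qquad u=\pm F\prod_{v\ \mathrm{real}}b_v,
\]
for some $F\in\C[\Omega_0]$.

We claim that $F$ is constant. Its bases have absolute value $1$, because $u$
and the $b_v$ are trigonometric. They are permuted by $G$, because automorphisms
fix $F$ up to sign. They are algebraic integers, because each is a base of $a$
times a product of powers of the units $\sigma(\eps)^{q/2}$. By Kronecker's
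theorem they are roots of unity. Since $\Omega_0$ has no torsion, the claim
follows.

Restoring $\xi$, we have shown that on each progression there are
constants $f_\xi$ with
\begin{equation}\label{shape}
u_\xi=f_\xi\prod_{v\ \mathrm{real}}b_v(\xi\eps^j).
\end{equation}
In particular $|j\,\delta(\xi\eps^j)|$ is a periodic function of $j$ times
$|N_{k/\Q}(T-2)|^{1/2}$.

\head{Proof of Theorem 1(b).}
Each $u_\xi$ is trigonometric on every residue class modulo $q$, and hence on all
$j\ge1$. So for $j\ge1$ the mass of $W_m$ at $j\ell_K$ is a trigonometric power
sum $p_K(j)$. The same formula holds for $j\le-1$, because $Q(j\ell_K)p_K(j)$ and
the mass of $QW_m$ at $j\ell_K$ are power sums that agree for $j\ge1$.
Therefore
\[
W_m=\kappa[0]+\sum_K\sum_{j\in\Z}p_K(j)\,[j\ell_K]
\]
for some constant $\kappa$.

By Poisson summation, the double sum transforms into a finite combination of
progressions $r_0+(2\pi/\ell_K)\Z$. The transform of $[0]$ is not discrete, so
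$\kappa=0$. Two distinct progressions share at most one point, so their
coefficients are differences of multiplicities, and hence integers. \done

\subsection*{Rare}

Formula (\ref{shape}) has one factor for every real place of $k$, and only $w$
free constants. We now show that with many real places the constants cannot be
chosen to satisfy (\ref{bal}).

Suppose $d>1000$ and $\delta\ne0$. Fix a field $K$ and a progression on which
the $f_\xi$ are not all zero. Equation (\ref{bal}) says $\sum_\xi u_\xi=0$.
Clearing the square roots from (\ref{shape}), we get
\begin{equation}\label{rel}
\sum_{\xi\in U}\kappa_\xi\prod_{v\ \mathrm{real}}\bigl(v(\xi)z_v-1\bigr)=0,
\qquad z_v=v(\eps^j),
\end{equation}
with constants $\kappa_\xi$ that are not all zero. To extract equations from
this, we need the multiplicative relations among the $z_v$.

Let $k_0=k\cap\R$, and put $h=[k_0:\Q]$ and $e=[k:k_0]$, so that $d=eh$ and
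$e\ge2$. The field $k_0$ is totally real, and contains $\xi+\xi^{-1}$ for
$\xi\in U$. So $K_0=k_0(U)$ is a CM field of degree $2h$.

Choose embeddings $\sigma_1=\mathrm{id},\sigma_2,\ldots,\sigma_h$ of $K_0$, one
over each embedding of $k_0$. The embeddings of $k$ fall into $h$
\emph{blocks} of size $e$, according to their restrictions to $k_0$. The first
block contains both non-real embeddings. We extend each embedding in the $i$th
block to $K=kK_0$ so that it agrees with $\sigma_i$. (We were free to make this
choice in the previous section.)

\head{Lemma 4.}
{\it If $\prod_\sigma\sigma(\eps)^{s_\sigma}$ is a root of unity, where the
$s_\sigma$ are integers, then $s_\sigma$ is constant on each block.}

\head{Proof.}
Apply $g\in G$ and take absolute values. Only two factors survive, those with
$g\sigma=\mathrm{id}$ and $g\tau=c$ on $k$. These lie in one block, so $g\sigma$
and $g\tau$ agree on $K_0$.

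Let $\iota$ be the involution of $K/k$. It inverts $\eps$, and acts as $c$ on
$K_0$. So $(g\sigma,g\tau)$ is either $(\mathrm{id},c\iota)$ or $(\iota,c)$.
In both cases $|g\sigma(\eps)|\,|g\tau(\eps)|=1$, whence $s_\sigma=s_\tau$.

Regarded as a function on $G$, then, $s$ is right invariant under both $H$ and
$c$. These generate $\Gal(\bar\Q/k_0)$. \done

\head{The case $e\ge3$.}
Expand (\ref{rel}) in the monomials $\prod z_v^{s_v}$, with $s_v\in\{0,1\}$.
Consider an exponent vector $s$ that is non-constant on every block but the
first. By Lemma 4, no other monomial has the same base, so its coefficient
vanishes. Thus
\[
\sum_\xi\kappa_\xi\prod_{i=1}^h\sigma_i(\xi)^{n_i}=0
\]
whenever $0\le n_1\le e-2$ and $1\le n_i\le e-1$ for $i\ge2$. Absorbing
$\prod_{i\ge2}\sigma_i(\xi)$ into $\kappa_\xi$, we see that the $w$ vectors
\begin{equation}\label{vone}
\bigotimes_{i=1}^h\bigl(1,\sigma_i(\xi)\bigr)^{\otimes(e-2)},\qquad \xi\in U,
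\end{equation}
are linearly dependent.

\head{The case $e=2$.}
Now $k=\bar k$. The norm of $\eps$ from $K$ to $K_0$ is $\eps/\bar\eps$. This is
a unit of absolute value $1$ in a CM field, hence a root of unity. So
$\omega=(\eps/\bar\eps)^j$ is constant along our progression. Put
$Z(\xi)=\omega\xi+\xi^{-1}$. For $i\ge2$, the two embeddings $v,v'$ in the $i$th
block satisfy $z_vz_{v'}=\sigma_i(\omega)$, and contribute
\[
(v(\xi)z_v-1)(v'(\xi)z_{v'}-1)
=\sigma_i(\xi)\bigl(\sigma_i(Z(\xi))-y_i\bigr),\qquad y_i=z_v+z_{v'} .
\]
By Lemma 4, the products of distinct $y_i$ are linearly independent functions of
$t$. So (\ref{rel}) is a linear relation among the vectors
\begin{equation}\label{vtwo}
\bigotimes_{i=2}^h\bigl(2,\sigma_i(Z(\xi))\bigr).
\end{equation}

Two elements $\xi\ne\xi'$ give the same $Z$ only when $\xi\xi'\omega=1$, that is,
when $\xi\eps^j$ and $\xi'\eps^j$ are complex conjugates. In that case
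$u_\xi=u_{\xi'}$, so the two terms of (\ref{rel}) are equal and do not cancel.
Hence the vectors (\ref{vtwo}) belonging to distinct values of $Z$ are linearly
dependent.

\head{Proof of Theorem 2(a).}
We show that these vectors are nearly orthogonal. Let $Z\ne Z'$ be integers of
$K_0$ whose conjugates have absolute value at most $\rho$. Put
$\Delta_i=|\sigma_i(Z-Z')|$. The norm of $Z-Z'$ is a nonzero integer, so
$\prod\Delta_i^2\ge1$, and therefore $\sum\Delta_i^2\ge h$.

Let $\gamma_i$ be the absolute value of the Hermitian inner product of the unit
vectors along $(\rho,\sigma_iZ)$ and $(\rho,\sigma_iZ')$. By Lagrange's identity,
\[
\gamma_i^2=1-\frac{\rho^2\Delta_i^2}{(\rho^2+|\sigma_iZ|^2)(\rho^2+|\sigma_iZ'|^2)}
\le\exp\Bigl(-\frac{\Delta_i^2}{4\rho^2}\Bigr).
\]
Normalize the vectors (\ref{vone}) and (\ref{vtwo}). For (\ref{vone}) take
$\rho=1$. Distinct vectors then have inner product at most
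\[
\exp(-(e-2)h/8)\le\exp(-d/24)
\]
in absolute value. For (\ref{vtwo}) take $\rho=2$. The omitted term
$\Delta_1^2$ is at most $16$, so the bound is
\[
\exp(-(h-16)/32)=\exp(-(d-32)/64).
\]
The second bound is the larger, so it serves in both cases.

The number of vectors is at most $w\le2\varphi(w)^2\le8h^2\le2d^2$, where
$\varphi$ is Euler's function. For $d>1000$ we have
\[
2d^2\exp(-(d-32)/64)<1 .
\]
So the Gram matrix is strictly diagonally dominant, and the vectors are
independent. This contradiction shows that $\delta=0$. \done

\head{Proof of Theorem 2(b).}
We may assume $2\le d\le1000$. Then every field $K$ has degree at most $2000$, so
$w\le N$ for an absolute constant $N$. By Lemma 2, at most $N$ values of
$\cos\theta$ occur at any one length. Since $\cos m\theta$ is a polynomial of
degree $m$ in $\cos\theta$, the equations (\ref{spin}) for $m=0,\ldots,N$ form a
Vandermonde system, and the geodesics match. \done

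\subsection*{Generic}

We now drop arithmeticity and prove Theorem 3. Here Balance is enough by
itself. By Lemma 1, the multipliers of both manifolds are units with $T\in k$.
Since $k$ is generic and $d\ge7$, we have $k\ne\bar k$ and
$k\cap\bar k=k\cap\R=\Q$. Thus $H$ and $\bar H$ generate $G$, and so do $H$ and
$c$.

\head{Lemma 5.}
{\it If $\Lambda$ and $\Lambda'$ are units with traces in $k$, and
$|\Lambda|=|\Lambda'|>1$, then $\Lambda'/\Lambda$ is a root of unity.}

\head{Proof.}
Let $x$ and $x'$ be the images of $\Lambda$ and $\Lambda'$ in
$\bar\Q^\times\otimes\Q$, written additively. We have
\[
x+cx=x'+cx'\ne0,
\]
and we want $x=x'$. The group $H$ acts on $x$ and $x'$ by sign characters $\chi$
and $\chi'$, which may be trivial. Likewise $\bar H$ acts on $cx$ and $cx'$ by
$\bar\chi$ and $\bar\chi'$. Decompose the displayed vector under
$H_0=H\cap\bar H$.

Suppose $\chi\ne\bar\chi$ on $H_0$. Then $x$ and $cx$ are its isotypic components,
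so $x'$ is $x$ or $cx$. If $x'=cx$, the line through $cx$ is stable under $H$ and
$\bar H$, and hence under $c$. This contradicts $\chi\ne\bar\chi$. So $x'=x$.

Otherwise the vector is isotypic, and all four characters agree on $H_0$. Then
$\chi\chi'$ is trivial, since $k\bar k$ contains no quadratic extension of $k$.
So $H$ acts on $x'-x$ by signs. So does $c$, which negates it, and hence so does
$G$. Some power of $\Lambda'/\Lambda$ therefore has degree at most $2$ over $\Q$.
It is a unit of absolute value $1$, and so a root of unity. \done

Suppose $\delta(\Lambda)\ne0$. By Lemma 5, all multipliers of the same length lie
in $U\Lambda$, where $U$ is the group of roots of unity $\xi$ with
$g\xi=\xi^{\chi(g)}$ for $g\in H$. For these $\xi$ we have
$\xi+\xi^{-1}\in k\cap\R=\Q$. So $U$ has order at most $6$.

Consider the rational function
\[
R(z)=\sum_{\xi\in U}\delta(\xi\Lambda)\,\frac{\xi z+1}{\xi z-1},
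\qquad\mbox{and put}\quad\beta=R(\Lambda).
\]
It has a pole at $z=1$, so it is not constant, and its degree is at most $6$.
Since
\[
\mathrm{Re}\,\frac{\Lambda+1}{\Lambda-1}=\frac{2\sinh\ell}{D(\Lambda)},
\]
Balance says exactly that $\beta$ is purely imaginary. Also $g\beta=\chi(g)\beta$
for $g\in H$. Therefore $\beta^2\in k\cap\R=\Q$.

So $\Lambda$ satisfies an equation $R(z)=\beta$ of degree at most $6$ over
$L=\Q(\beta,U)$, which is $\Q$ or a compositum of quadratic fields.
As $k$ has no quadratic subfield, $k\cap L=\Q$, and so $[kL:L]=d\ge7$.
Hence $T$ cannot generate $k$. It must be rational, and so an integer.
This is the first statement of Theorem 3.

At any length where $\delta$ survives, it is thus supported on $\pm e^\ell$,
with opposite signs at these two points. So $M$ itself has a geodesic with
$T\in\Z$. Finally, if $M$ and $M'$ are isospectral on both functions and 1-forms,
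then the Hodge decomposition shows that they agree in spin $1$. Equation
(\ref{spin}) for $m=0$ and $m=1$ then gives $\delta(\pm e^\ell)=0$. \done

\subsection*{Remarks}

\paragraph*{Congruence groups.}
For Vign\'eras's pairs, the difference between the spectra comes from Hecke
characters of quadratic extensions of $k$. This rests on the work of Labesse and
Langlands \cite{lablang}, which Rajan \cite{rajan} brought into the subject.
Bartel and Page \cite{bp} turned it into explicit criteria. They found
orbifolds isospectral on functions but not on 1-forms, and orbifolds isospectral
on all forms but not representation equivalent. They also showed that Vign\'eras
pairs differ in only $O(\sqrt\lambda)$ eigenvalues below $\lambda$.

Formula (\ref{shape}) has the shape that this theory predicts, and that is where
to look for its meaning. What is new in Theorem 1 is that isospectrality
\emph{forces} this shape, however the pair was made. That includes noncongruence
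groups, to which the automorphic argument does not apply.

\paragraph*{How much must one hear?}
Doyle and Rossetti \cite{dr2} proved that the function spectrum determines the
representation spectrum of a hyperbolic 2-orbifold. In dimension three, Kelmer
\cite{kelmer} showed that all but finitely many spins determine the rest.
Theorem 2(b) says that for arithmetic manifolds, handedness aside, a fixed finite
set of spins does the job.

\paragraph*{Borrowed ideas.}
Recovering a trace field from elements with large Galois group, as in Lemma 1,
is an idea of Prasad and Rapinchuk \cite{pr}. The Galois theory of lengths behind
Lemma 2 is close to that of Chinburg, Hamilton, Long and Reid \cite{chlr}, who
proved that arithmetic manifolds with the same lengths are commensurable.
Lemma 4 adapts Salem's argument for the multiplicative independence of the
conjugates of a Salem number.

\paragraph*{Spectral rigidity.}
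Katz and McReynolds \cite[Theorem B]{km} identify the manifolds isospectral to
certain principal congruence manifolds $X$, under the extra hypothesis that their
complex lengths occur among those of $X$. If $k\ne\bar k$, then $\delta=0$ gives
equality of complex lengths, handedness included, for a suitable orientation.
So their extra hypothesis can be dropped when $k\ne\bar k$ and Theorem 2(a) or
Theorem 3 applies.

\paragraph*{What is left.}
We have made no effort to optimize the constants $1000$ and $N$, and we expect
the true values to be small. Theorem 1 omits $d=2$, and Theorem 3 has an
exception, for the same reason: geodesics with $T\in\Z$ can balance in infinitely
many quadratic fields, and our method isolates one field only from finitely many
others. We have not treated non-integral traces, or non-arithmetic manifolds whose
trace field is not generic of degree at least $7$. It is natural to guess that a
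manifold with a subtle twin is always arithmetic, but we have not proved this.

\end{document}
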